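\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Ext}{\mathsf{Ext}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\poly}{poly}

\title{Pseudorandom bits for wide reversible programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit pseudorandom generators for products over large groups and, more generally, for reversible computation with logarithmic memory.

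\begin{enumerate}
\item We fool permutation branching programs of length $n$ and width $\poly(n)$, with any set of accepting states, using a seed of $O(\log^2 n/\log\log n)$ bits. The error can be as small as $2^{-\log^{0.99}n}$. This covers products over every group of polynomial order. The best previous seed length for this class was Nisan's $O(\log^2 n)$, even for constant error, and no spectral analysis of the Impagliazzo--Nisan--Wigderson generator can improve on it. Our seed length remains $o(\log^2 n)$ if $n^{o(1)}$ layers of the program are arbitrary.

\item For every finite group $G$ and constant error, a seed of $O(\log(n|G|)\log\log(n|G|))$ bits fools the $n$-step random walk on every Cayley graph of $G$ in statistical distance. It also fools every product over $G$ for almost every ordering of the factors.

\item The bound in (1) is optimal among recursive generators that treat the two parts of their output as black boxes, for programs that read $\Theta(\log n)$ bits per step.
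\end{enumerate}

Both generators are analyzed by charging the error of each recycling step to the entropy that the state of the program gains during that step.
\end{abstract}

\section{Introduction}

The benchmark in pseudorandomness for small memory is Nisan's generator \cite{Nis92}. It fools read-once branching programs of length $n$ and polynomial width with a seed of $O(\log^2 n)$ bits, whereas $O(\log n)$ bits suffice non-explicitly. The recently announced proof that $\mathrm{L}=\mathrm{BPL}$ \cite{Ope26} does not construct a generator, and it leaves this gap open. See \cite{HH23} for a survey.

We write $\Delta$ for statistical distance, $U$ for a uniform string, and $\log$ for the base-2 logarithm.

\begin{definition}[Pseudorandom generators (PRGs)]
A map $P$ from $\zo^s$ to $(\zo^a)^n$ \emph{$\eps$-fools} a function $f$ if $\Delta(f(P(U)),f(U))\le\eps$. Its \emph{seed length} is $s$. It is \emph{explicit} if it can be evaluated in time polynomial in $n$ and $s$.
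\end{definition}

\begin{definition}[Programs and products]
A \emph{program} of length $n$ and width $w$ on $a$-bit symbols consists of a start state in $[w]$ and maps $\tau_{i,\sigma}\colon[w]\to[w]$, for $i\in[n]$ and $\sigma\in\zo^a$. On input $(\sigma_1,\ldots,\sigma_n)$ it applies $\tau_{1,\sigma_1},\ldots,\tau_{n,\sigma_n}$ in this order and outputs the final state. Layer $i$ is \emph{reversible} if every $\tau_{i,\sigma}$ is a permutation. In a \emph{permutation program} all layers are reversible.

A \emph{product} over a finite group $G$ is a function $f_1(\sigma_1)\cdots f_n(\sigma_n)$, where $f_i\colon\zo^a\to G$. It is computed by a permutation program of width $|G|$.
\end{definition}

Fooling the final state is the same as fooling every set of accepting states. We take $a=1$ unless stated otherwise.

\paragraph{PRGs for small groups and small width.}
Our starting point is the work of Lee and Viola \cite{LV25}. They fool the products $\prod_i g_i^{\sigma_i}$ over a fixed $p$-group with optimal seed length $O_G(\log(n/\eps))$, and they ask for better generators for other groups. For an arbitrary fixed group, and for permutation programs of constant width, the Impagliazzo--Nisan--Wigderson (INW) generator \cite{INW94} has seed length $O(\log n\log(1/\eps))$ \cite{KNP11,De11,Ste12}. Braverman, Rao, Raz, and Yehudayoff \cite{BRRY14} obtained a logarithmic dependence on the width, at the price of a $\log n\log\log n$ term. Cohen, Doron, and Goldgraber \cite{CDG26} recently removed that term. Their seed length
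\begin{equation}\label{eq:cdg}
O\bigl(\log n\cdot\log(w/\eps)\bigr)
\end{equation}
is the state of the art for permutation programs.

\paragraph{PRGs for large groups and polynomial width.}
For $w=\poly(n)$, the bound \eqref{eq:cdg} is no better than Nisan's, even when $\eps$ is constant. Hoza, Pyne, and Vadhan \cite{HPV24} proved that \eqref{eq:cdg} cannot be improved by any analysis of the INW generator that uses only the spectral gaps of its expanders.

Shorter seeds are known if the problem is relaxed. With a single accepting state, $O(\log n\,(\log\log n+\log(1/\eps)))$ bits suffice for every width \cite{HPV21}. If the outputs may carry signed weights, $\widetilde O(\log^{3/2}n)$ bits suffice \cite{PV21}. Commutative groups have nearly optimal generators \cite{GKM18}. To our knowledge, no seed length $o(\log^2n)$ was known for polynomial-width permutation programs, nor for products over all groups of polynomial order.

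\paragraph{PRGs from extractors.}
Nisan and Zuckerman \cite{NZ96} and Armoni \cite{Arm98} recycle the seed with extractors rather than expanders; see also \cite{RR99}. Chen and Ta-Shma \cite{CT25} recast these generators as an INW recursion whose blocks have unequal lengths. For arbitrary programs this approach saves a factor of about $\log(\log w/\log(n/\eps))$ over Nisan's bound. The term $\log(n/\eps)$ comes from adding up $n$ errors, and it cancels the saving when $w=\poly(n)$.

\subsection{Our results}

We show that the $n$ errors do not add up when the program is reversible. Only irreversible layers have to be paid for one by one.

\begin{theorem}\label{thm:main}
Let $n,w\ge2$, $a\ge1$, $0\le q\le n$, and $0<\eps\le1/2$. Put
\[
\kappa:=\Bigl\lceil\log\frac{a(q+1)\log(nw)}{\eps}\Bigr\rceil .
\]
There is an explicit PRG that $\eps$-fools all programs of length $n$ and width $w$ on $a$-bit symbols with at most $q$ irreversible layers. Its seed length is
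\[
a+O\Bigl(\log w+\kappa\log n+\frac{\log n\cdot\log w}{\log(2+(\log w)/\kappa)}\Bigr).
\]
\end{theorem}

The generator does not need to know where the irreversible layers are. For $q=n$ we essentially recover Armoni's bound. For smaller $q$ we go below $\log^2n$ at polynomial width.

\begin{corollary}\label{cor:poly}
Programs of length $n$ and width $n^{O(1)}$ with at most $q$ irreversible layers are $\eps$-fooled by an explicit PRG with seed length
\begin{enumerate}
\item $O(\log^2n/\log\log n)$, if $(q+1)/\eps\le2^{(\log n)^{1-\gamma}}$ for a constant $\gamma\in(0,1)$;
\item $o(\log^2n)$, if $(q+1)/\eps=n^{o(1)}$.
\end{enumerate}
The case $q=0$ includes all permutation programs of polynomial width, and all products over groups of order $n^{O(1)}$.
\end{corollary}

\begin{proof}
By adding idle states we may assume that $\log w=\Theta(\log n)$. In Theorem~\ref{thm:main} we have $\kappa=O((\log n)^{1-\gamma})$ in the first case, and $\kappa=o(\log n)$ in the second.
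\end{proof}

More generally, for permutation programs and constant error, Theorem~\ref{thm:main} improves \eqref{eq:cdg} by a factor $\Omega(\log\log w)$ whenever $2^{(\log\log n)^2}\le w\le n^{O(1)}$.

\paragraph{Random walks and random orderings.}
For groups we can do much better when the factors are shuffled. Given a product $f$ and a permutation $\pi$ of $[n]$, let
\[
f^\pi(\sigma_1,\ldots,\sigma_n):=f_{\pi(1)}(\sigma_1)\cdots f_{\pi(n)}(\sigma_n).
\]

\begin{theorem}\label{thm:walks}
Let $G$ be a nontrivial finite group, $n\ge2$, $a\ge1$, and $0<\eps\le1/2$. Put $\kappa:=\lceil\log(a\log(n|G|)/\eps)\rceil$. There is an explicit PRG $P$ with seed length
\[
a+O\bigl(\kappa\log(n|G|)\bigr)
\]
such that every product $f$ of length $n$ over $G$ on $a$-bit symbols satisfies
\[
\E_\pi\,\Delta\bigl(f^\pi(P(U)),f^\pi(U)\bigr)\le\eps ,
\]
where $\pi$ is a uniform permutation. The generator depends on $G$ only through its order.
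\end{theorem}

Applying the theorem with error $\eps^2$, we $\eps$-fool all but an $\eps$ fraction of the orderings of any product. If all the $f_i$ are equal, there is nothing to average over. Thus $P$ fools the $n$-step walk on every directed Cayley graph of $G$ of degree $2^a$, whether or not the walk has mixed. In comparison, the walks of Reingold, Trevisan, and Vadhan \cite{RTV06} approximate the stationary distribution.

For $|G|=\poly(n)$ and constant error the seed length is $O(\log n\log\log n)$, down from $O(\log^2n)$. This is optimal up to the factor $\log\log n$: any distribution within distance $1/2$ of the sum of $n$ bits in $\mathbb Z_{n+1}$ has support size $\Omega(\sqrt n)$.

\paragraph{Limits of the recursion.}
Finally, we show that Theorem~\ref{thm:main} gets as much as possible from recursions of its kind.

\begin{definition}[Black-box recursion]\label{def:bb}
A generator is a \emph{black-box recursion for width $w$} if it outputs a single uniform symbol, or if it is a concatenation $P(u)=P_L(L(u))\circ P_R(R(u))$ such that:
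\begin{enumerate}
\item $P_L$ and $P_R$ are black-box recursions for width $w$;
\item for uniform $u$, each of $L(u)$ and $R(u)$ is uniform;
\item for all permutations $A_x$ and $B_z$ of $[w]$, indexed by the seeds of $P_L$ and of $P_R$, the states $B_{R(u)}(A_{L(u)}(1))$ and $B_z(A_x(1))$ are within distance $1/4$, where $u,x,z$ are uniform and independent.
\end{enumerate}
\end{definition}

The shape of the recursion tree and the maps $L,R$ are unrestricted. The generator of Theorem~\ref{thm:main} is a prefix of such a recursion.

\begin{theorem}\label{thm:lower}
Let $w\ge16$ and $a\ge\log w$. A black-box recursion for width $w$ that outputs $n$ symbols of $a$ bits has seed length $\Omega(\log n\cdot\log w/\log\log w)$.
\end{theorem}

\paragraph{Techniques.}
For Theorem~\ref{thm:main} we use the unbalanced recursion of \cite{CT25}. A seed $(x,y)$ is split into a seed $x$ for the left part of the output and a seed for the right part, which is extracted from $x$ using $y$. Going left shortens the seed by $|y|$ bits. Going right shortens it by about $\log w$ bits, since we must discard what the state may know about $x$. When $|y|$ is much smaller than $\log w$, a tree that leans to the left has many more leaves than a balanced one.

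We take $|y|=O(\log\log n)$. Each of about $n$ extractions then has error $\eta=1/\poly\log n$, which is far too large for a union bound. We bound the error of one extraction instead by
\[
O(\eta)\cdot\bigl(\text{information in the state about }x\;+\;\text{variance due to the right part}\bigr).
\]
In a reversible program this information equals the increase in the entropy of the state. So it sums to at most $\ln w$ over an entire level of the tree. The variances, which are those of the probability of eventually accepting, nearly telescope as well. For Theorem~\ref{thm:walks} we use that shuffling the factors tells us where the entropy is gained.

Several ideas here have precedents. Charging errors to a quantity with a bounded sum is the approach of \cite{BRRY14}, and \cite{CDG26} pairs a forward weight with a backward one. Those weights can be polynomial in $w$, while ours are logarithmic. Telescoping quadratic forms appear in \cite{AKM+20,HPV21,CHL+23}. Extractors for Kullback--Leibler divergence are studied in \cite{Agr19}, and the number of irreversible layers is used as a parameter in \cite{MRT19}. The new ingredients are the entropy--variance inequality (Lemma~\ref{lem:ev}) and the way it is summed along a level (Claim~\ref{claim:stretch}).

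\subsection{Future directions and open problems}

For worst-case programs our saving is only a factor $\log\log n$, and it disappears when the error is $1/\poly(n)$. Also, unlike the generators of \cite{LV25}, ours must be read from left to right. In particular, we do not settle the challenge in \cite{LV25} concerning $\mathbb S_3$ with small error.

Can polynomial-width permutation programs be fooled with $\log^{1.99}n$ bits? Theorem~\ref{thm:lower} says that a black-box recursion will not do. Products over groups may be easier: does Theorem~\ref{thm:walks} hold for every ordering? Finally, extending Corollary~\ref{cor:poly} to $q=n$ would improve Nisan's generator for all programs of polynomial width.

\section{Proof of Theorem~\ref{thm:main}}

Throughout, $x,y,z$ denote independent uniform elements of finite sets $X,Y,Z$. Means and variances of functions are taken under the uniform distribution. We need a sampler whose guarantees scale with the variance of the function being sampled.

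\begin{definition}[Recyclers]\label{def:rec}
Given $\Rec\colon X\times Y\to Z$ and $\beta\colon Z\to[0,1]$, let
\[
D_\beta(x):=\E_y\beta(\Rec(x,y))-\E\beta .
\]
We call $\Rec$ an \emph{$(\eta,\delta)$-recycler} if $\Rec(x,y)$ is uniform on $Z$ and, for every $\beta$,
\begin{enumerate}
\item[(a)] $\E_x D_\beta(x)^2\le\eta^2\Var\beta$, and
\item[(b)] $\Pr_x[\,|D_\beta(x)|>\eta\,]\le\delta\Var\beta$.
\end{enumerate}
\end{definition}

\begin{lemma}[Explicit recyclers]\label{lem:rec}
There is a constant $c$ such that the following holds. Let $m\ge1$ and $\eta,\delta\in(0,1/2]$, and let $d$ and $k$ be integers with
\[
d\ge c\log\frac m{\eta\delta},\qquad k\ge c\log\frac{m\log(1/\delta)}\eta .
\]
Then there is an $(\eta,\delta)$-recycler $\zo^{m+d}\times\zo^k\to\zo^m$ computable in time $\poly(m,d,k)$.
\end{lemma}

A \emph{step} consists of a recycler $\Rec\colon X\times Y\to Z$ together with maps $A_x,B_z\colon[w]\to[w]$. It defines two transition matrices. The \emph{independent} matrix $I$ moves a state $s$ to $B_z(A_x(s))$. The \emph{correlated} matrix $C$ moves it to $B_{\Rec(x,y)}(A_x(s))$. The step is \emph{reversible} if all its maps are permutations. We write distributions as row vectors and functions as column vectors.

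The next lemma is the heart of the proof. Its bound does not depend on the number of steps.

\begin{lemma}[One level]\label{lem:level}
Let $w\ge2$ and $\eta\le1/48$. Consider $N$ steps with $(\eta,\eta/(2w))$-recyclers, at most $q$ of which are not reversible. For every distribution $p$ on $[w]$,
\[
\Delta(pI_1\cdots I_N,\ pC_1\cdots C_N)\le66\,\eta\,(q+1)\log w .
\]
\end{lemma}

We prove Lemma~\ref{lem:level} in Section~\ref{sec:level} and Lemma~\ref{lem:rec} in Section~\ref{sec:rec}. First we derive the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be a sufficiently large integer constant, and set
\begin{gather*}
\rho:=2+\Bigl\lceil\frac{\log w}\kappa\Bigr\rceil,\qquad k:=K\kappa,\qquad r_0:=\Bigl\lceil\frac{\log n}{\log\rho}\Bigr\rceil,\qquad\ell_0:=\rho r_0,\\
\eta:=\frac\eps{66(q+1)(r_0+\ell_0)\log w},\qquad\delta:=\frac\eta{2w}.
\end{gather*}

\emph{The generator.} For $0\le r\le r_0$ and $0\le\ell\le\ell_0$ we define a generator $P_{r,\ell}$ with seed length $m(r,\ell):=a+(\rho r+\ell)k$. If $r=0$ or $\ell=0$, it outputs the first $a$ bits of its seed. Otherwise it parses the seed as $(x,y)$ with $|y|=k$, and outputs
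\[
P_{r,\ell}(x,y):=P_{r,\ell-1}(x)\circ P_{r-1,\ell}(\Rec(x,y)).
\]
Here $\Rec\colon\zo^{m(r,\ell-1)}\times\zo^k\to\zo^{m(r-1,\ell)}$ is an $(\eta,\delta)$-recycler.

We check that Lemma~\ref{lem:rec} supplies these recyclers. Each of $a$, $q+1$, $1/\eps$, $\log n$, $\log w$ is at most $2^\kappa$. Hence $\rho$, $r_0$, $\ell_0$, $1/\eta$, and $\log(1/\delta)$ are at most $2^{O(\kappa)}$, and $m(r,\ell)\le K2^{O(\kappa)}$. The hidden constants do not depend on $K$. So for an absolute constant $c'$ it is enough to have
\[
k\ge c'(\kappa+\log K),\qquad d\ge c'(\kappa+\log w+\log K).
\]
We have $k=K\kappa$ and $d=m(r,\ell-1)-m(r-1,\ell)=(\rho-1)k\ge K(\kappa+\log w)$. Both conditions hold when $K$ is large.

By Pascal's rule, $P_{r,\ell}$ outputs $\binom{r+\ell}r$ symbols. Since $\binom{r_0+\ell_0}{r_0}\ge\rho^{r_0}\ge n$, we can define $P$ as the first $n$ symbols of $P_{r_0,\ell_0}$. Each symbol is computed by walking down the recursion tree, whose depth is at most $r_0+\ell_0$. So $P$ is explicit. Its seed length is
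\[
a+2\rho kr_0\le a+2K(3\kappa+\log w)\Bigl(1+\frac{\log n}{\log\rho}\Bigr),
\]
which is within the claimed bound.

\emph{The error.} Pad the program with identity layers, so that it reads the whole output of $P_{r_0,\ell_0}$. For $0\le j\le r_0+\ell_0$, let the $j$-th \emph{cut} of the tree consist of the nodes at depth $j$ and the leaves at smaller depth. Let $\mathcal H_j$ be the distribution obtained by giving each node of this cut an independent uniform seed, and concatenating the outputs. Then $\mathcal H_0=P_{r_0,\ell_0}(U)$, and $\mathcal H_{r_0+\ell_0}$ is uniform.

Each node of the $j$-th cut defines a step. For an internal node, $A_x$ is the map applied by the layers under its left child when that child has seed $x$. The map $B_z$ is defined likewise for the right child. For a leaf, $A_x$ is the map applied by its layer on seed $x$, the sets $Y$ and $Z$ are single points, and $B_z$ is the identity. The constant map is a recycler for all parameters.

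Under $\mathcal H_j$ the program follows the correlated matrices of these steps. Under $\mathcal H_{j+1}$ it follows the independent ones. Every layer lies under exactly one node of the cut, so at most $q$ steps are not reversible. By Lemma~\ref{lem:level}, the final states under $\mathcal H_j$ and $\mathcal H_{j+1}$ are within distance $\eps/(r_0+\ell_0)$. Summing over $j$ completes the proof.
\end{proof}

\section{Entropy and variance}

This section collects the inequalities used in the remaining proofs. Shannon entropy $H$ and Kullback--Leibler divergence $\KL$ are measured in nats.

\paragraph{Densities.}
A \emph{density} on $X$ is a nonnegative function $\mu$ with mean $1$. We write $\Ent\mu:=\E[\mu\ln\mu]$. Entropy controls the small deviations of $\mu$ from $1$ quadratically, and the large ones linearly.

\begin{claim}\label{claim:split}
Let $\mu$ be a density. Write $\mu-1=\alpha+\gamma$, where $\alpha:=\min(\mu,2)-1$ and $\gamma:=\max(\mu-2,0)$. Then
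\[
\tfrac14\E\alpha^2+\tfrac12\E\gamma\le\Ent\mu\qquad\text{and}\qquad\Pr[\mu<1/2]\le16\Ent\mu .
\]
\end{claim}

\begin{proof}
Let $\psi(u):=u\ln u-u+1$, so that $\Ent\mu=\E\psi(\mu)$. We have $\psi(1)=\psi'(1)=0$ and $\psi''(u)=1/u$. Hence $\psi(u)\ge(u-1)^2/4$ for $0\le u\le2$. For $u\ge2$, convexity gives $\psi(u)\ge\psi(2)+(u-2)\ln2\ge1/4+(u-2)/2$. So $\psi(\mu)\ge\alpha^2/4+\gamma/2$ pointwise. The second inequality follows because $\alpha^2>1/4$ whenever $\mu<1/2$.
\end{proof}

The next claim is where reversibility enters.

\begin{claim}\label{claim:gain}
Let $s$ have distribution $p$ on a finite set, let $(A_x)_{x\in X}$ be permutations of that set, and let $p'$ be the distribution of $A_x(s)$. For $t$ in the support of $p'$, let
\[
\mu_t(x):=p(A_x^{-1}(t))/p'(t).
\]
Then $\mu_t$ is the density of $x$ conditioned on $A_x(s)=t$, and
\[
H(p')-H(p)=\sum_tp'(t)\Ent\mu_t=\E_x\KL(p\circ A_x^{-1}\,\|\,p')\ \ge\ 0 .
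\]
This quantity is the mutual information between $x$ and $A_x(s)$.
\end{claim}

\begin{proof}
The first assertion is Bayes' rule. The weighted sum, the average divergence, and the mutual information all equal
\[
\E_x\sum_tp(A_x^{-1}(t))\bigl(\ln p(A_x^{-1}(t))-\ln p'(t)\bigr).
\]
Since each $A_x$ is a permutation, this is $-H(p)+H(p')$.
\end{proof}

\paragraph{Recycling a weak seed.}
An extractor guarantees error $\eta$ whenever the density of its input is bounded. A recycler makes a much smaller error if, in addition, the density is close to uniform and the test is close to constant.

\begin{lemma}[Entropy--variance inequality]\label{lem:ev}
Let $\Rec$ be an $(\eta,\delta)$-recycler with $\eta\le1/2$. Let $\mu$ be a density on $X$ with $\mu\le\eta/\delta$, and let $\beta\colon Z\to[0,1]$. Then
\begin{align}
\bigl|\E[\mu D_\beta]\bigr|&\le2\eta\,(\Ent\mu+\Var\beta),\label{eq:ev1}\\
\Var\beta&\le3\E_x\Bigl[\mu(x)\Var_y\beta(\Rec(x,y))\Bigr]+6\Ent\mu .\label{eq:ev2}
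\end{align}
\end{lemma}

\begin{proof}
Write $D:=D_\beta$, and take $\alpha,\gamma$ from Claim~\ref{claim:split}. Since $\Rec(x,y)$ is uniform, $\E D=0$. So $\E[\mu D]=\E[\alpha D]+\E[\gamma D]$. By Cauchy--Schwarz and property (a),
\[
|\E[\alpha D]|\le\eta\sqrt{\E\alpha^2\cdot\Var\beta}\le\tfrac\eta2\bigl(\E\alpha^2+\Var\beta\bigr).
\]
Using $|D|\le1$, $\gamma\le\eta/\delta$, and property (b),
\[
|\E[\gamma D]|\le\eta\E\gamma+\tfrac\eta\delta\Pr[|D|>\eta]\le\eta\,(\E\gamma+\Var\beta).
\]
Adding these bounds and applying Claim~\ref{claim:split} gives \eqref{eq:ev1}.

For \eqref{eq:ev2}, let $F(x):=\Var_y\beta(\Rec(x,y))$, which lies in $[0,1/4]$. By the law of total variance and property (a),
\[
\E F=\Var\beta-\E D^2\ge\tfrac34\Var\beta .
\]
On the other hand, $F\le2\mu F$ wherever $\mu\ge1/2$. Therefore
\[
\E F\le2\E[\mu F]+\tfrac14\Pr[\mu<1/2]\le2\E[\mu F]+4\Ent\mu .
\]
Combining the last two displays gives \eqref{eq:ev2}.
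\end{proof}

\paragraph{Small-bias generators.}
A map $S\colon\zo^k\to\zo^m$ is \emph{$\lambda$-biased} if $|\E_y(-1)^{\langle v,S(y)\rangle}|\le\lambda$ for every nonzero $v$. Explicit such maps exist with $k=O(\log(m/\lambda))$ \cite{NN93}. For $\beta\colon\zo^m\to\mathbb R$ we write $\beta_S(z):=\E_y\beta(z\oplus S(y))$. Parseval's identity gives the following.

\begin{fact}\label{fact:bias}
If $S$ is $\lambda$-biased, then $\E\beta_S=\E\beta$ and $\Var\beta_S\le\lambda^2\Var\beta$.
\end{fact}

\section{Analysis of one level: Proof of Lemma~\ref{lem:level}}\label{sec:level}

In this section $\eta\le1/48$, and all steps use $(\eta,\delta)$-recyclers with $\delta=\eta/(2w)$. We treat single steps and reversible stretches separately. The first claim is the usual analysis of recycling by an extractor.

\begin{claim}\label{claim:single}
For every step and every distribution $p$, we have $\Delta(pI,pC)\le2\eta$.
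\end{claim}

\begin{proof}
Fix $\varphi\colon[w]\to[0,1]$, and let $\beta_t(z):=\varphi(B_z(t))$. Then
\[
p(C-I)\varphi=\E_{s\sim p,\,x}D_{\beta_{A_x(s)}}(x).
\]
By property (b) and a union bound, except with probability $w\delta\le\eta$ over $x$ we have $|D_{\beta_t}(x)|\le\eta$ for all $t$. Also $|D_{\beta_t}|\le1$ always.
\end{proof}

\begin{claim}\label{claim:stretch}
For $N$ reversible steps and every distribution $p$,
\[
\Delta(pI_1\cdots I_N,\ pC_1\cdots C_N)\le64\,\eta\log w .
\]
\end{claim}

\begin{proof}
Let $p_0$ be the average of $p$ and the uniform distribution. Every $I_i$ and $C_i$ is a mixture of permutations, so it preserves the uniform distribution. Thus replacing $p$ by $p_0$ exactly halves the distance.

Fix a test $\varphi_N\colon[w]\to[0,1]$. We move the distribution forward with the independent matrices, and the test backward with the correlated ones:
\[
p_i:=p_{i-1}I_i,\qquad\varphi_{i-1}:=C_i\varphi_i .
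\]
The advantage of the test is
\begin{equation}\label{eq:tele}
p_N\varphi_N-p_0\varphi_0=\sum_{i=1}^Np_{i-1}(I_i-C_i)\varphi_i .
\end{equation}

\emph{The error of one step.} Let $\Rec_i,A_{i,x},B_{i,z}$ be the data of step $i$. Let $p_i'$ be the distribution of $A_{i,x}(s)$ for $s\sim p_{i-1}$, and let $\mu_{i,t}$ be the conditional densities of Claim~\ref{claim:gain}. By the choice of $p_0$, we have $p_i'(t)\ge1/(2w)$ for every $t$. Hence $\mu_{i,t}\le2w=\eta/\delta$, and Lemma~\ref{lem:ev} applies. Define $\beta_{i,t}(z):=\varphi_i(B_{i,z}(t))$ and
\[
g_i:=\sum_tp_i'(t)\Ent\mu_{i,t},\qquad v_i:=\sum_tp_i'(t)\Var\beta_{i,t}.
\]
Conditioning on the middle state $t=A_{i,x}(s)$ gives
\[
p_{i-1}(C_i-I_i)\varphi_i=\sum_tp_i'(t)\E\bigl[\mu_{i,t}D_{\beta_{i,t}}\bigr].
\]
So by \eqref{eq:ev1},
\begin{equation}\label{eq:err1}
|p_{i-1}(C_i-I_i)\varphi_i|\le2\eta\,(g_i+v_i).
\end{equation}
The same argument applies to the pointwise square $\varphi_i^2$. Squaring is $2$-Lipschitz on $[0,1]$, so $\Var(\beta_{i,t}^2)\le4\Var\beta_{i,t}$. Therefore
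\begin{equation}\label{eq:err2}
|p_{i-1}(C_i-I_i)\varphi_i^2|\le2\eta\,(g_i+4v_i).
\end{equation}
It remains to bound $g:=\sum_ig_i$ and $v:=\sum_iv_i$.

\emph{The entropy sum.} Claim~\ref{claim:gain} gives $g_i=H(p_i')-H(p_{i-1})$. Applied to the permutations $B_{i,z}$, it also gives $H(p_i')\le H(p_i)$. Thus
\[
g\le H(p_N)-H(p_0)\le\ln w .
\]

\emph{The variance sum.} This sum does not telescope directly, because the $p_i$ and the $\varphi_i$ come from different chains. We bound it in terms of itself. Let
\[
W_i:=p_{i-1}\bigl(C_i\varphi_i^2-\varphi_{i-1}^2\bigr)=\E_{s\sim p_{i-1}}\Var_{x,y}\ \varphi_i\bigl(B_{i,\Rec_i(x,y)}(A_{i,x}(s))\bigr).
\]
Fixing $x$ can only decrease the variance on average. So
\[
W_i\ge\sum_tp_i'(t)\E_x\Bigl[\mu_{i,t}(x)\Var_y\beta_{i,t}(\Rec_i(x,y))\Bigr],
\]
and \eqref{eq:ev2} yields $v_i\le3W_i+6g_i$. In the other direction, \eqref{eq:err2} gives
\[
\sum_iW_i=\sum_i\bigl(p_i\varphi_i^2-p_{i-1}\varphi_{i-1}^2\bigr)+\sum_ip_{i-1}(C_i-I_i)\varphi_i^2\le1+2\eta\,(g+4v).
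\]
Hence $v\le3+6g+6\eta g+24\eta v$. As $\eta\le1/48$, this implies $v\le6+13g$.

By \eqref{eq:tele} and \eqref{eq:err1}, the advantage of the test is at most $2\eta(g+v)\le\eta(12+28\ln w)$. The distance for the original $p$ is at most twice this, and $24+56\ln w\le64\log w$ for $w\ge2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Split the sequence into at most $q$ irreversible steps and at most $q+1$ reversible stretches. Change these pieces from independent to correlated, one at a time. Claims~\ref{claim:single} and~\ref{claim:stretch} hold for every starting distribution, and later transitions cannot increase statistical distance. The total is at most $2\eta q+64\eta(q+1)\log w\le66\eta(q+1)\log w$.
\end{proof}

\section{Explicit recyclers: Proof of Lemma~\ref{lem:rec}}\label{sec:rec}

We use the extractor for high min-entropy of \cite{GW97,RVW00}, followed by one more expander step. What needs proof is the factor $\Var\beta$ in property (b). The building block is the following extractor, viewed as a sampler as in \cite{Zuc97}.

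\begin{lemma}[\cite{GUV09}]\label{lem:guv}
For all $d\ge2b\ge2$ and $\xi\in(0,1/2]$ there is a polynomial-time map $\Ext\colon\zo^d\times\zo^{k_1}\to\zo^b$ with $k_1=O(\log(d/\xi))$ that has the following property. If $V$ has min-entropy at least $2b$, then $\Ext(V,U)$ is within distance $\xi$ of uniform.
\end{lemma}

It follows that every $F\colon\zo^b\to[0,1]$ satisfies
\begin{equation}\label{eq:samp}
\Pr_v\Bigl[\,\bigl|\E_{y_1}F(\Ext(v,y_1))-\E F\bigr|>\xi\Bigr]\le2^{2b+1-d}.
\end{equation}
Indeed, fewer than $2^{2b}$ strings $v$ can err in each direction. Otherwise the uniform distribution on them would contradict the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Let $\lambda:=\eta\sqrt{\delta/8}$. Take a $\lambda$-biased map $S\colon\zo^b\to\zo^m$ with $b=O(\log(m/(\eta\delta)))$, and an $\eta$-biased map $T\colon\zo^{k_2}\to\zo^m$ with $k_2=O(\log(m/\eta))$. Take $\Ext$ from Lemma~\ref{lem:guv}, with
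\[
\xi:=\eta/2,\qquad d:=3b+2+\lceil\log(1/(\delta\eta^2))\rceil .
\]
For $x=(u,v)\in\zo^m\times\zo^d$ and $y=(y_1,y_2)$, define
\[
\Rec(x,y):=u\oplus S(\Ext(v,y_1))\oplus T(y_2).
\]
The lengths $d$ and $k=k_1+k_2$ are of the order stated in the lemma. Larger values are handled by ignoring bits. The output is uniform because $u$ is.

Fix $\beta$, and let $\bar\beta:=\E\beta$. For $s\in\zo^b$ put $F_u(s):=\beta_T(u\oplus S(s))$, so that
\[
D_\beta(u,v)=\E_{y_1}F_u(\Ext(v,y_1))-\bar\beta .
\]
By Jensen's inequality and Fact~\ref{fact:bias}, $\E D_\beta^2\le\Var\beta_T\le\eta^2\Var\beta$. This is property (a).

For (b), suppose that $|D_\beta(u,v)|>\eta$. Then one of the following two events occurs.
\begin{enumerate}
\item $|\E F_u-\bar\beta|>\eta/2$. Since $\E F_u=(\beta_T)_S(u)$, Fact~\ref{fact:bias} and Chebyshev's inequality bound the probability of this event by $4\lambda^2\Var\beta/\eta^2=(\delta/2)\Var\beta$.

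\item Some $s$ has $|F_u(s)-\bar\beta|>\eta$, and also $|\E_{y_1}F_u(\Ext(v,y_1))-\E F_u|>\eta/2$. The first condition depends only on $u$. By Chebyshev's inequality and a union bound, it has probability at most $2^b\Var\beta/\eta^2$. For each fixed $u$, the second condition has probability at most $2^{2b+1-d}$ by \eqref{eq:samp}. By the choice of $d$, the product of these bounds is at most $(\delta/2)\Var\beta$.
\end{enumerate}
Adding the two probabilities gives (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:walks}}

We now use a balanced recursion that spends no $\log|G|$ bits on any level, except near the top. Property (b) is no longer available. What replaces it is that, in a group, one distance bounds the influence of the right block for all middle states at once.

For distributions $p,r$ on $G$, we write $p*r$ for the distribution of the product of independent samples. We identify a group element with its point mass.

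\begin{claim}\label{claim:node}
Let $p,r$ be distributions on $G$, let $A,B\colon\zo^m\to G$, and let $S\colon\zo^k\to\zo^m$ be $\lambda$-biased with $\lambda\le1/2$. Let $\nu_A$, $\nu_B$, and $\omega$ be the distributions of $A(x)$, $B(z)$, and $A(x)B(x\oplus S(y))$. Put
\[
g:=H(p*\nu_A)-H(p),\qquad h:=H(\omega*r)-H(r),\qquad b:=\Bigl(\E_z\Delta(B(z)*r,\ \nu_B*r)^2\Bigr)^{1/2}.
\]
Then
\[
\Delta(p*\omega*r,\ p*\nu_A*\nu_B*r)\le(2g+4\lambda\sqrt g)\,b\qquad\text{and}\qquad b^2\le3h .
\]
\end{claim}

\begin{proof}
Fix $\varphi\colon G\to[0,1]$. Apply Claim~\ref{claim:gain} to right multiplication by $A(x)$, obtaining $p'=p*\nu_A$ and densities $\mu_t$. Split $\mu_t-1=\alpha_t+\gamma_t$ as in Claim~\ref{claim:split}. Let
\[
\beta_t(z):=\E_{u\sim r}\varphi(tB(z)u),\qquad D_t:=(\beta_t)_S-\E\beta_t,\qquad\theta(z):=\Delta(B(z)*r,\nu_B*r).
\]
Since $\E D_t=0$, the advantage of $\varphi$ is $\sum_tp'(t)\E[(\alpha_t+\gamma_t)D_t]$.

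For \emph{every} $t$ we have $|\beta_t(z)-\E\beta_t|\le\theta(z)$. Hence $|D_t|\le\theta_S$ pointwise, and $\E D_t^2\le\lambda^2b^2$ by Fact~\ref{fact:bias}. By Cauchy--Schwarz and Claims~\ref{claim:split} and~\ref{claim:gain}, the terms with $\alpha_t$ contribute at most $\lambda b\sqrt{4g}$.

For the remaining terms let $\Gamma:=\sum_tp'(t)\gamma_t$. Then $0\le\Gamma\le\sum_tp'(t)\mu_t=1$, and so $\E\Gamma^2\le\E\Gamma\le2g$. These terms contribute at most
\[
\E[\Gamma\theta_S]\le\E\Gamma\cdot\E\theta+\sqrt{\Var\Gamma\cdot\Var\theta_S}\le2gb+\lambda b\sqrt{2g}.
\]
This proves the first inequality.

For the second, recall that any two distributions satisfy $\Delta(Q,Q')^2\le\|\sqrt Q-\sqrt{Q'}\|_2^2\le\KL(Q\|Q')$. Let $\xi(z):=\sqrt{B(z)*r}\in\mathbb R^G$. The variance of a vector will mean the sum of the variances of its coordinates. For independent $z,z'$, convexity gives
\[
b^2\le\E\Delta(B(z)*r,\ B(z')*r)^2\le\E\|\xi(z)-\xi(z')\|_2^2=2\Var\xi .
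\]
By the law of total variance and Fact~\ref{fact:bias},
\[
\tfrac34\Var\xi\le\E_x\Var_y\xi(x\oplus S(y)).
\]
For fixed $x$, left multiplication by $A(x)$ only permutes coordinates. So, writing $Q_{x,y}:=A(x)B(x\oplus S(y))*r$, the right-hand side equals
\[
\E_x\Var_y\sqrt{Q_{x,y}}\le\E_{x,y}\bigl\|\sqrt{Q_{x,y}}-\sqrt{\omega*r}\bigr\|_2^2\le\E_{x,y}\KL(Q_{x,y}\,\|\,\omega*r)=h .
\]
The last equality is Claim~\ref{claim:gain}. Thus $b^2\le8h/3$.
\end{proof}

Next we locate the entropy gain. For identical steps, the argument below is the monotonicity of entropy increments used by Kaimanovich and Vershik \cite{KV83}.

\begin{claim}\label{claim:exch}
Let $(\nu_1,\ldots,\nu_N)$ be an exchangeable random sequence of distributions on $G$. Each of
\[
H(\nu_1*\cdots*\nu_N)-H(\nu_1*\cdots*\nu_{N-1})\quad\text{and}\quad H(\nu_1*\cdots*\nu_N)-H(\nu_2*\cdots*\nu_N)
\]
has expectation at most $(\ln|G|)/N$.
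\end{claim}

\begin{proof}
Fix the $\nu_i$, and draw independent $u_i\sim\nu_i$. The $j$-th increment $H(u_1\cdots u_j)-H(u_1\cdots u_{j-1})$ is the mutual information between $u_j$ and $u_1\cdots u_j$. For $j\ge2$, data processing bounds it by the mutual information between $u_j$ and $u_2\cdots u_j$. By exchangeability, the latter has the same expectation as the $(j-1)$-st increment. So the expected increments are non-increasing. Their sum is at most $\ln|G|$, which proves the first bound. The second is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Let $L:=\log|G|$. For a large constant $K_0$ and a larger integer constant $K$, set
\[
\lambda:=\frac\eps{K_0L\log n},\qquad M_0:=\bigl\lceil(K_0L/\eps)^4\bigr\rceil,\qquad k:=K\kappa .
\]
Let $Q_0$ be the identity on $\zo^a$. For $j\le\log n$ define
\[
Q_{j+1}(x,y):=Q_j(x)\circ Q_j(x\oplus S_j(y)),
\]
where $S_j\colon\zo^k\to\zo^{a+jk}$ is $\lambda$-biased. Such maps exist because $(a+jk)/\lambda\le K2^{O(\kappa)}$, with a hidden constant independent of $K$.

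Let $n_j:=\lfloor n/2^j\rfloor$, and let $J\ge0$ be least with $n_{J+1}<M_0$. For $j\le J$, let $\mathcal H_j$ consist of $n_j$ independent copies of $Q_j(U)$, followed by one independent copy of $Q_i(U)$ for each $i<j$ such that $n_i$ is odd, in decreasing order of $i$. Each $\mathcal H_j$ has $n$ symbols, and $\mathcal H_0$ is uniform.

\emph{The lower levels.} Fix $j<J$, and let $M:=n_{j+1}\ge M_0$. The distributions $\mathcal H_j$ and $\mathcal H_{j+1}$ differ only in their first $2M$ blocks of $2^j$ symbols, which are independent of the rest. So we may ignore the rest.

Let $F_i(x)\in G$ be the product of the $i$-th block of factors of $f^\pi$ on input $Q_j(x)$. Since $\pi$ is uniform, $(F_1,\ldots,F_{2M})$ is exchangeable. Let $\nu_i$ be the distribution of $F_i(x)$, and let $\omega_i$ be that of $F_{2i-1}(x)F_{2i}(x\oplus S_j(y))$. For $i\in[M]$ apply Claim~\ref{claim:node} with
\[
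p=\nu_1*\cdots*\nu_{2i-2},\qquad A=F_{2i-1},\qquad B=F_{2i},\qquad r=\omega_{i+1}*\cdots*\omega_M,
\]
and call the resulting quantities $g_i,h_i,b_i$. By the triangle inequality,
\[
\Delta(\nu_1*\cdots*\nu_{2M},\ \omega_1*\cdots*\omega_M)\le\sum_{i=1}^M(2g_i+4\lambda\sqrt{g_i})\,b_i .
\]

Note that $b_i$ is determined by $F_{2i},\ldots,F_{2M}$. Conditioned on these, $F_1,\ldots,F_{2i-1}$ are still exchangeable. So by Claim~\ref{claim:exch} the conditional expectation of $g_i$ is at most $L/i$. The sequence $\omega_i,\ldots,\omega_M$ is also exchangeable, which gives
\[
\E b_i\le\sqrt{3\E h_i}\le\sqrt{3L/(M-i+1)} .
\]
The expected distance is therefore at most
\[
\sum_{i=1}^M\Bigl(\frac{2L}i+4\lambda\sqrt{\frac Li}\Bigr)\sqrt{\frac{3L}{M-i+1}}=O\Bigl(\frac{L^{3/2}\log M}{\sqrt M}+\lambda L\Bigr).
\]
The value of $M$ at least doubles each time $j$ decreases. Summing over $j<J$, we get
\[
\E_\pi\Delta\bigl(f^\pi(\mathcal H_J),f^\pi(U)\bigr)=O\bigl(L^{3/2}M_0^{-3/8}+\lambda L\log n\bigr),
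\]
which is at most $\eps/2$ when $K_0$ is large.

\emph{The top levels.} The distribution $\mathcal H_J$ consists of $n'\le\min(n,2M_0+\log n)$ independent pieces. Each has a seed of at most $a':=a+Jk$ bits. As a function of these seeds, $f^\pi$ is a permutation program of length $n'$ and width $|G|$ on $a'$-bit symbols. We define $P$ by drawing the seeds from the generator of Theorem~\ref{thm:main}, with $q=0$ and error $\eps/2$. Both $\log n'$ and the parameter $\kappa$ of that theorem are $O(\kappa)$. So the seed length of $P$ is
\[
a'+O(L+\kappa\log n+\kappa L)=a+O\bigl(\kappa\log(n|G|)\bigr).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

We show that every left turn in the recursion tree costs one bit of seed, and every right turn costs almost $\log w$ bits. As in the lower bounds of \cite{HPV21,HPV24}, the left part records information about its seed, and the right part checks it.

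Consider an internal node with seed length $s$, whose children have seed lengths $s_L$ and $s_R$. All seeds in the tree have length at least $a\ge\log w$, and $s\ge\max(s_L,s_R)$.

\begin{claim}\label{claim:turns}
We have $s\ge s_L+1$ and $s>s_R+\log w-2$.
\end{claim}

\begin{proof}
Suppose that $s=s_L$. Then $L$ is a bijection. Let $B_z$ swap states $1$ and $2$ if the first bit of $z$ is $1$, and be the identity otherwise. Let $A_x:=B_{R(L^{-1}(x))}$. The correlated final state is always $1$, while the independent one is $1$ with probability $1/2$. This contradicts Definition~\ref{def:bb}.

Next suppose that $F:=2^{s-s_R}\le w/4$. For each $z$, the set $N(z):=L(R^{-1}(z))$ has at most $F$ elements. Choose $h\colon\zo^{s_L}\to[w]$ uniformly at random. Let $A_x$ be a permutation with $A_x(1)=h(x)$. Let $B_z$ be a permutation that maps $h(N(z))$ into $[F]$ and depends only on the values of $h$ on $N(z)$.

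The correlated final state always lies in $[F]$. For independent $x$ and $z$, we have $x\in N(z)$ with probability at most $F/2^{s_L}\le1/4$. If $x\notin N(z)$, then $B_z(h(x))$ is uniform over the choice of $h$, so it lies in $[F]$ with probability at most $1/4$. Hence for some $h$ the two final states are at distance at least $1/2$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $s$ be the seed length at the root, and let $t:=\log w-2\ge2$. By Claim~\ref{claim:turns}, every path from the root to a leaf has at most $s$ turns, of which at most $s/t$ go right. Distinct leaves give distinct sets of positions for the right turns. So
\[
n\le\sum_{i\le s/t}\binom si\le2^{O(s(\log t)/t)},
\]
and $s=\Omega(t\log n/\log t)$.
\end{proof}

\end{document}
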